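\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\Poly}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mesh}{\mathcal{T}_h}
\newcommand{\VV}{\mathcal{V}_h}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GNT}{\Gamma_{\tilde N}}
\newcommand{\tol}{\mathrm{tol}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\dv}{\operatorname{div}}

\title[An almost linear time solver for the Stokes and Oseen equations]{An almost linear time solver for the Stokes and Oseen equations on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the saddle point systems that arise from the mass conserving mixed stress (MCS) method and from related divergence-free discretizations of the Stokes and Oseen equations. On a quasi-uniform mesh with $N$ elements they can be solved deterministically in $O(N^{1+\delta})$ operations per digit of accuracy, for every $\delta>0$. No-slip, free-slip and outflow conditions may be mixed arbitrarily. The bound involves neither the inf-sup constant nor the topology of the domain, and the Reynolds number enters only through the cell P\'eclet number. For the symmetric gradient there is an additional Korn factor, which we bound by a local quantity when there is no traction boundary. The solver uses aggregation on an expander hierarchy and adds artificial viscosity on the coarse levels.
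\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rr^d$, $d\in\{2,3\}$, be a bounded, connected Lipschitz polytope. For a viscosity $\nu>0$, a divergence-free wind $b$ and a force $f$, the Oseen equations for the velocity $u$ and the pressure $p$ read
\begin{equation}\label{eq:oseen}
 -\dv(\nu\,\mathsf{D}u)+(b\cdot\nabla)u+\nabla p=f,\qquad \dv u=0\qquad\text{in }\Omega .
\end{equation}
Here $\mathsf Du$ is either $\nabla u$ or its symmetric part $\eps(u)$, and $b=0$ gives the Stokes equations. With $\mathsf t:=(\nu\,\mathsf Du-pI)n$, and with subscripts $n$ and $t$ for normal and tangential parts, we admit four boundary conditions:
\begin{equation}\label{eq:bc}
 u=0\ \text{ on }\Gamma_D,\qquad u_n=0,\ \mathsf t_t=0\ \text{ on }\Gamma_S,\qquad
 u_t=0,\ \mathsf t_n=0\ \text{ on }\GNT,\qquad \mathsf t=0\ \text{ on }\Gamma_N .
\end{equation}
We assume that $\Gamma_D$ has positive measure, and call $\GNT\cup\Gamma_N$ the open boundary.

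Kogler, Lederer and Sch\"oberl \cite{KLS} condense the MCS discretization \cite{GLS} of the Stokes problem to a system for velocity and pressure. They precondition the velocity by an auxiliary space method \cite{Xu} and the pressure by a mass matrix, and they take care to keep the Korn constant of $\Omega$ out of the velocity estimate. Their complete solver still depends on the geometry in two ways. An optimal preconditioner for conforming elements is assumed to be available, and the pressure estimate contains the inf-sup constant of $\Omega$. That constant degenerates in long channels \cite{CO} and in porous media. The underlying question therefore remains: can a discrete flow problem be solved at a cost nearly proportional to its size, whatever the domain?

Recent work replaces the pressure mass matrix by norms adapted to the geometry. Such norms are known for slender domains \cite{SKKM} and for periodic arrays of pillars \cite{XXZGX}. For no-slip walls, Xin, Xie and Gong \cite{XXG} prove a continuous norm equivalence whose constants depend only on the Hardy constant of $\Omega$. Remark~\ref{rem:slip} below shows that no norm of this kind is uniformly valid once slip walls are allowed. For the Oseen equations, augmented Lagrangian preconditioners \cite{BO,FMW} are observed to be nearly insensitive to the Reynolds number, but we know of no bound on their total cost that is uniform in the domain.

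Uniform bounds do exist for scalar problems. Graph Laplacians \cite{ST}, scalar elliptic Finite Element systems \cite{BHV}, block diagonally dominant matrices \cite{KLPSS} and Eulerian directed Laplacians \cite{CKPPRSV} can all be solved in almost linear time. None of these classes admits a divergence constraint, and some slightly larger classes are as hard as general linear systems \cite{KZ}. As far as we know, the geometry-independent bounds for \eqref{eq:oseen} in the literature exceed $N$ by a power of $N$, where $N$ is the number of elements. Nested dissection, for example, takes $O(N^{3/2})$ operations for $d=2$ and $O(N^2)$ for $d=3$.

Our main result, Theorem~\ref{thm:main}, is that the discrete problem can be solved to relative accuracy $\tol$ in
\[
 O\big((\kappa N)^{1+\delta}\log(2/\tol)\big)
\]
operations, for every $\delta>0$ and with a constant independent of $\Omega$, $\nu$, $b$ and the boundary conditions. For $\mathsf Du=\nabla u$ the number $\kappa$ is of order $1+\Pe$, where $\Pe:=h\|b\|_\infty/\nu$ is the cell P\'eclet number. For $\mathsf Du=\eps(u)$ it is multiplied by a discrete Korn constant. No auxiliary preconditioner is assumed.

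The proof balances two rates. Every network has an aggregation that reduces the number of couplings by a factor $r$, while piecewise constants approximate with a constant of about $r^2$. A contrast $r^2$ can be removed in about $r$ iterations, even in the presence of convection, so each level costs about as much as the previous one. The main observation is that this same contrast pays for multiplying the viscosity of the coarse problem by $r$. The coarse problem then has the structure of the fine one, and the losses do not accumulate. The divergence constraint is replaced by a nonlocal penalty that stays sparse under aggregation.

Several ingredients are borrowed. The aggregates form a boundary-linked expander hierarchy in the sense of Goranci, R\"acke, Saranurak and Tan \cite{GRST}. We build it from \cite{LS,BCKLPPSS} with the trimming idea of \cite{SW}. The accelerated iteration is that of Eyre and Milton \cite{EM}. Recursive acceleration, rescaled aggregation and aggregates of large conductance appear in \cite{AV}, \cite{Bl} and \cite{KMT}, respectively.

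\paragraph{Outline}
Section~\ref{sec:notation} fixes notation. Section~\ref{sec:fem} introduces the spaces, the networks and two technical lemmas, whose proofs are in the Appendix. Section~\ref{sec:problem} states the discrete problem and the main theorem. Section~\ref{sec:frame} collects the iterations we need and eliminates the pressure. Section~\ref{sec:velocity} constructs the multilevel solver and completes the proof.

\section{Notation}\label{sec:notation}

Let $\mesh$ be a shape regular, quasi-uniform simplicial mesh of $\Omega$ with $N\ge2$ elements and largest diameter $h$. Each boundary facet belongs to one of the four parts in \eqref{eq:bc}. The $L^2$ inner product and norm on a set $D$ are $(\cdot,\cdot)_D$ and $\|\cdot\|_D$, without subscript if $D=\Omega$. We write $\Pi^l$ for the $L^2$ projection onto polynomials of degree $l$ on an element or facet, and $|\cdot|$ for the Euclidean norm. On an interior facet $n$ points out of the side marked $+$, and $[u]:=u^+-u^-$. On a boundary facet $[u]:=u$.

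For a symmetric bilinear form we abbreviate $A(u):=A(u,u)$. A form $G$ is \emph{bounded by $\Gamma$ in $A$} if $|G(u,v)|\le\Gamma A(u)^{1/2}A(v)^{1/2}$. For nonnegative weights $\mu$ on a finite set we put $\mu(S):=\sum_{x\in S}\mu_x$ and $\|u\|_\mu^2:=\sum_x\mu_x|u_x|^2$, and we write $\langle\mu\rangle$ for the total weight.

The constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $d$, the polynomial degree $k$, the shape regularity and quasi-uniformity constants, and parameters that are declared fixed, such as $\delta$. They never depend on $\Omega$. Costs are counted in exact arithmetic operations.

\section{Finite Elements and networks}\label{sec:fem}

For $k\ge1$ we use the spaces of \cite{KLS}, with slip walls added:
\begin{align*}
 V_h&:=\{u\in\mathrm{BDM}^k(\mesh): u_n=0\text{ on }\Gamma_D\cup\Gamma_S\},\\
 \hat V_h&:=\{\hat u: \hat u|_F\in\Poly^{k-1}(F,\rr^d)\text{ is tangential on each facet }F,\ \hat u=0\text{ on }\Gamma_D\cup\GNT\},\\
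 Q_h&:=\{p: p|_T\in\Poly^{k-1}(T)\text{ for all }T\in\mesh\}.
\end{align*}
If there is no open boundary, $Q_h$ is restricted to mean value zero. Elements $(u,\hat u)$ of $\VV:=V_h\times\hat V_h$ are denoted by $u$ alone, and differential operators and jumps act on the first component. We set
\[
 \|u\|_{0,h}^2:=\sum_T\|u\|_T^2+h\|\hat u\|_{\partial T}^2,\qquad
 \|u\|_{1,h}^2:=\sum_T\|\nabla u\|_T^2+h^{-1}\|\Pi^{k-1}(u-\hat u)_t\|_{\partial T}^2,
\]
and define $\|u\|_{\eps,h}$ like $\|u\|_{1,h}$, with $\eps(u)$ in place of $\nabla u$.

A \emph{network} is a connected graph $(X,E)$ with $N$ vertices and degrees at most a fixed $\Delta$, together with ground weights $\sigma_x\in[0,\Delta]\cap N^{-2}\mathbb Z$ such that $\max_x\sigma_x\ge1$. The edges in $E$ have weight $w_{xy}=1$. We add a vertex $o$ and join it to each $x\in X$ by an edge of weight $w_{xo}=\sigma_x$. Functions $u:X\to\rr^{d'}$, with $d'$ fixed, are extended by $u_o=0$. Every vertex is joined to $o$ by at most $N$ edges of weight at least one. Hence
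\begin{equation}\label{eq:poinc}
 \ell(u):=\sum_{xy}w_{xy}|u_x-u_y|^2\quad\text{satisfies}\quad |u|^2\le N^2\ell(u).
\end{equation}
A \emph{mass} is a vector of integers $m_x\ge\deg x+\sigma_x$. A \emph{wind} is a family $b_{xy}=-b_{yx}$ on $E$ with $|b_{xy}|\le1$ and $|\sum_yb_{xy}|\le\sigma_x$. With $b_{xo}:=-\sum_yb_{xy}$ it becomes a circulation, so the skew form
\[
 c(u,v):=\frac12\sum_{xy\in E}b_{xy}(u_y\cdot v_x-u_x\cdot v_y)
\]
equals $\frac12\sum b_{xy}(u_y-u_x)\cdot(v_x+v_y)$, where this sum also includes the edges to $o$.

Consider a partition of $X\cup\{o\}$. The classes that do not contain $o$ are called \emph{aggregates}, and an edge between different classes is \emph{cut}. The space of the partition consists of the functions that are constant on each class, and therefore zero on the class of $o$. Its \emph{cut degree} $\beta_x$, $x\in X$, is the total weight of the cut edges at $x$. The number of aggregates and the number of cut edges in $E$ are both at most $\langle\beta\rangle$. For $u$ in the space of the partition and arbitrary $v$, only cut edges contribute to $\ell(u)$ and to the second expression for $c(u,v)$. This gives
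\begin{equation}\label{eq:cut}
 \ell(u)\le2\|u\|_\beta^2,\qquad |c(u,v)|\le\ell(u)^{1/2}\|v\|_\beta .
\end{equation}

\subsection{Technical results}

\subsubsection{A Korn inequality with a local constant}
For a boundary facet $F$ in $\Gamma_D$, $\Gamma_S$ or $\GNT$, let $R_F$ be $I$, $nn^T$ or $I-nn^T$, respectively. Let $\theta\in(0,1]$ be such that, at each boundary vertex $z$, the nonzero eigenvalues of $\sum_{F\ni z}R_F$ are at least $\theta^2$. One can take $\theta=1$ whenever all facets in $\Gamma_S\cup\GNT$ are perpendicular to coordinate axes. This covers voxel geometries, and arbitrary no-slip obstacles in a box.

\begin{lemma}\label{lem:korn}
If $k\ge2$ and $\Gamma_N=\emptyset$, then $\|u\|_{1,h}\lesssim\theta^{-1}\|u\|_{\eps,h}$ for all $u\in\VV$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:korn}.
\end{proof}

\subsubsection{An aggregation hierarchy}

\begin{lemma}\label{lem:hier}
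Fix $J\in\mathbb N$ and $\eta>0$. Let a network with mass $m$ be given, let $M:=\langle m\rangle$, and let $r$ be the least integer with $r^J>(J+2)M$. In $O(M^{1+\eta})$ operations one can compute successively coarser partitions $\PP_0,\dots,\PP_J$, starting with the singletons, and a number $1\le\Lambda\lesssim M^\eta$ with the following properties. Denote their spaces by $V_j$ and their cut degrees by $\beta^j$, and put
\[
 \mu^j:=r^{-j}m+\beta^j,\qquad\omega^j:=\mu^j+r\beta^{j+1}.
\]
\begin{enumerate}
\item[(i)] All aggregates are connected in $(X,E)$, $\langle\mu^j\rangle\le(j+2)r^{-j}M$, and $V_J=\{0\}$.
\item[(ii)] For $j<J$, the projection $\Pi_j:V_j\to V_{j+1}$ that is orthogonal in $\|\cdot\|_{\omega^j}$ satisfies
\begin{equation}\label{eq:approx}
 \|u-\Pi_ju\|_{\omega^j}^2+r\,\ell(\Pi_ju)\le\Lambda r^2\ell(u)\qquad\forall u\in V_j .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
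See Appendix~\ref{app:hier}.
\end{proof}

\section{The discrete flow problem}\label{sec:problem}

Let $a_h$ be a symmetric form on $\VV$ that is a sum of positive semidefinite element contributions. Let $b\in H(\dv,\Omega)$ be piecewise polynomial with $\dv b=0$, for instance a previous discrete velocity. The standard upwind form is the sum of
\begin{align*}
 c_h(u,v)&:=\frac12\sum_T\Big(((b\cdot\nabla)u,v)_T-((b\cdot\nabla)v,u)_T\Big)
 +\frac12\sum_{F\not\subset\partial\Omega}\int_Fb_n(u^-\cdot v^+-u^+\cdot v^-),\\
 j_h(u,v)&:=\frac12\sum_F\int_F|b_n|\,[u]\cdot[v].
\end{align*}
On the open boundary it includes the usual backflow penalty. We put $K_h:=a_h+j_h+c_h$ and $\|u\|_E^2:=K_h(u,u)=a_h(u)+j_h(u)$. Given $f\in\VV'$ and $g\in Q_h$, we seek $(u,p)\in\VV\times Q_h$ with
\begin{equation}\label{eq:system}
 K_h(u,v)-(p,\dv v)=f(v)\quad\forall v\in\VV,\qquad\dv u=g .
\end{equation}
Let $\nu_*>0$ and $\kappa\ge1$ be numbers such that
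\begin{equation}\label{eq:ass}
 h\|b\|_\infty\le\nu_*,\qquad
 \kappa^{-1}\nu_*\|u\|_{1,h}^2\le a_h(u)\le\nu_*h^{-2}\|u\|_{0,h}^2\quad\forall u\in\VV .
\end{equation}
The input consists of the mesh, the local matrices, the facet integrals of $b_n$ and $|b_n|$, and $\nu_*$ and $\kappa$.

\begin{theorem}\label{thm:main}
Fix $\delta>0$ and assume \eqref{eq:ass}. For every $\tol\in(0,1)$, a deterministic algorithm computes in
\[
 O\big((\kappa N)^{1+\delta}\log(2/\tol)\big)
\]
operations, setup included, a pair $(\tilde u,\tilde p)\in\VV\times Q_h$ with $\dv\tilde u=g$ and
\[
 \nu_*\|u-\tilde u\|_{1,h}^2+\nu_*^{-1}\|p-\tilde p\|^2\le\tol^2\big(\nu_*\|u\|_{1,h}^2+\nu_*^{-1}\|p\|^2\big),
\]
where $(u,p)$ is the unique solution of \eqref{eq:system}.
\end{theorem}

The proof is completed in Section~\ref{ssec:aux}. The upper bound in \eqref{eq:ass} leaves room for further terms in $a_h$: a time derivative or an anisotropic drag tensor of size $O(\nu_*h^{-2})$, and wall friction of size $O(\nu_*h^{-1})$.

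\begin{corollary}
If $\Pe\lesssim1$, then \eqref{eq:system} can be solved in $O(N^{1+\delta}\log(2/\tol))$ operations, uniformly in the domain, in both of the following cases.
\begin{enumerate}
\item[(i)] $a_h$ is the $H(\dv)$-conforming hybrid DG form \cite{LeS} for $\mathsf Du=\nabla u$, with a fixed, sufficiently large penalty. The boundary conditions \eqref{eq:bc} are arbitrary.
\item[(ii)] $a_h$ is the condensed MCS form of \cite{KLS} for $\mathsf Du=\eps(u)$, with $k\ge2$, $\Gamma_N=\emptyset$ and $\theta\gtrsim1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Both forms are sums of positive semidefinite element contributions. In case (i), $a_h\sim\nu\|\cdot\|_{1,h}^2$. In case (ii), \cite[Lemma~5]{KLS} gives $a_h\sim\nu\|\cdot\|_{\eps,h}^2$. That lemma applies because $\VV$ is a subspace of the space obtained by counting $\Gamma_S$ as part of $\Gamma_N$. By Lemma~\ref{lem:korn} and an inverse inequality, \eqref{eq:ass} holds in both cases with $\nu_*\sim\nu$ and $\kappa\lesssim1$.
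\end{proof}

\begin{remark}\label{rem:slip}
With slip walls the Schur complement $S(p):=\sup_v(p,\dv v)^2/\|v\|_{1,h}^2$ is not equivalent to a scalar diffusion energy. Let $\Omega=\big((0,L+1)\times(0,3)\big)\setminus\big([0,L]\times[1,2]\big)$, with a mesh of size $h\sim1$ that resolves the line $x_1=L$. Let $\Gamma_D$ be the boundary on $x_1=0$, $\Gamma_S$ the horizontal boundary, and $\Gamma_N$ the rest. Take $p=1$ on the lower arm, $p=-1$ on the upper arm and $p=0$ for $x_1>L$. Then $(p,\dv v)$ is the difference of the fluxes through two nearby unit segments, so $S(p)\lesssim1$. The field $v=(\min(x_1,L),0)$ shows that $S(|p|)\ge2L$. Weighted Laplacians, weighted $L^2$ norms and the sum-space norms built from them do not increase when $p$ is replaced by $|p|$. Each of them therefore misses $S$ by a factor of at least order $L$.
\end{remark}

\subsection{Stability estimates}
We rescale so that $h=\nu_*=1$. Until the last part of Section~\ref{ssec:aux} we treat the case
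\begin{equation}\label{eq:core}
 \|b\|_\infty\le1,\qquad\|u\|_{1,h}^2\le a_h(u)\lesssim\|u\|_{0,h}^2 .
\end{equation}

The \emph{velocity network} has $X=\mesh$, and its edges are the interior facets. Its ground weight $\sigma_T$ is $\int_{\partial T\cap\partial\Omega}|b_n|$, plus one if $T$ has a facet in $\Gamma_D$, rounded up to a multiple of $N^{-2}$. The flux of $b$ from $T$ to $T'$ defines a wind $b_{TT'}$, because $\dv b=0$ and facets have measure at most one.

Let $Pu\in(\rr^d)^X$ be the vector of element means of $u$. We assign the interior degrees of freedom of $\VV$ to their element, and those of each facet to one adjacent element. For $\bar u\in(\rr^d)^X$, let $\mathcal I\bar u\in\VV$ be the function whose degrees of freedom assigned to $T$ are those of the constant field $\bar u_T$. The norm $\|\cdot\|_{0,h}$ is equivalent to the Euclidean norm of the degrees of freedom.

\begin{lemma}\label{lem:stab}
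For all $u,v\in\VV$,
\begin{gather}
 \|u-\mathcal IPu\|_{0,h}^2+\ell(Pu)\lesssim\|u\|_E^2\lesssim\|u\|_{0,h}^2\lesssim N^2\|u\|_E^2,\label{eq:stab1}\\
 |K_h(u,v)|\lesssim\|u\|_E\|v\|_{0,h},\qquad|c_h(u,v)-c(Pu,Pv)|\lesssim\|u\|_E\|v\|_E.\label{eq:stab2}
\end{gather}
\end{lemma}
\begin{proof}
Write $\bar u=Pu$ and $\bar v=Pv$. Local Poincar\'e and trace inequalities give
\begin{equation}\label{eq:local}
 \sum_T\|u-\bar u_T\|_T^2+\|u_nn+\hat u-\bar u_T\|_{\partial T}^2\lesssim\|u\|_{1,h}^2 .
\end{equation}
This bounds $u-\mathcal I\bar u$. The function $u_nn+\hat u$ is single valued and vanishes on $\Gamma_D$, so \eqref{eq:local} also bounds the jumps of $\bar u$ and its values next to $\Gamma_D$. The term $\int_{\partial\Omega}|b_n||\bar u|^2$ is bounded by $j_h(u)$ and \eqref{eq:local}. By \eqref{eq:poinc}, which does not need the rounding, rounding the ground weights at most doubles $\ell$. This proves the first inequality in \eqref{eq:stab1}. The second follows from \eqref{eq:core} and a trace inequality, and the third from the first and \eqref{eq:poinc}.

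The form $c_h$ is defined for all piecewise polynomial fields, and integration by parts gives
\[
 c_h(u,v)=\sum_T((b\cdot\nabla)u,v)_T-\frac12\sum_{F\not\subset\partial\Omega}\int_Fb_n[u]\cdot(v^++v^-)-\frac12\int_{\partial\Omega}b_n\,u\cdot v .
\]
Hence $|c_h(u,v)|\lesssim|u|_b\|v\|$, where $|u|_b^2:=\sum_T\|\nabla u\|_T^2+\sum_{F\not\subset\partial\Omega}\|[u]\|_F^2+\int_{\partial\Omega}|b_n||u|^2$. The bounds above show $|u|_b+|\bar u|_b\lesssim\|u\|_E$ for $u\in\VV$, which gives the first estimate in \eqref{eq:stab2}. For the second, note that $c_h(\bar u,\bar v)=c(\bar u,\bar v)$ and
\[
 c_h(u,v)-c_h(\bar u,\bar v)=c_h(u,v-\bar v)-c_h(\bar v,u-\bar u),
\]
and use \eqref{eq:local}.
\end{proof}

\section{Preconditioning framework}\label{sec:frame}

\subsection{Nested iterations}
Let $M\ge2$ be the size parameter, which will be $N$ or the total mass. A number or matrix is \emph{tame} if its Euclidean norm is at most a fixed power of $M$. All forms inverted below have tame matrices with tame inverses, and all norms are equivalent to the Euclidean one up to tame factors. For coercive forms this follows from \eqref{eq:poinc} and \eqref{eq:stab1}. We say that $K$ has a \emph{solver of cost $T$} if, for each fixed $C$, a linear map within distance $M^{-C}$ of $K^{-1}$ can be applied in $O(T)$ operations.

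Inexact inner solves are handled as follows. Suppose that a linear stationary iteration contracts by $1-\gamma$, with $\gamma^{-1}$ tame, and that $K^{-1}f$ is a tame linear image of $f$ and the fixed point. Suppose that one step consists of tame linear operations and one application of $\hat K^{-1}$. Then $O(\gamma^{-1}\log M)$ steps, started at zero, reach the accuracy $M^{-C}|f|$. Replacing $\hat K^{-1}$ by an approximation within $M^{-C'}$ perturbs the step by a tame multiple of $M^{-C'}$, so the conclusion persists for $C'$ large. Thus a solver for $\hat K$ yields a solver for $K$. We nest this argument only a bounded number of times.

The first lemma is the classical damped iteration for coercive forms, with a skew part kept in the preconditioner.

\begin{lemma}\label{lem:damped}
Let $D$ be symmetric positive definite and $c$ skew. Let $G$ be bounded by $\Gamma$ in $D$, with $G(u,u)\ge\gamma D(u)$ and $\gamma>0$. Put $\tau:=\Gamma^2/\gamma$. Then the iteration
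\[
 u\mapsto u+(\tau D+c)^{-1}\big(f-(G+c)u\big)
\]
contracts by $(1-\gamma^2/\Gamma^2)^{1/2}$ in the norm of $D$.
\end{lemma}
\begin{proof}
Choose coordinates in which $D=I$. The errors satisfy $(\tau+c)e^+=(\tau-G)e$. Testing with $e^+$ gives
$\tau^2|e^+|^2\le|(\tau-G)e|^2\le(\tau^2-2\tau\gamma+\Gamma^2)|e|^2=\tau^2(1-\gamma^2/\Gamma^2)|e|^2$.
\end{proof}

The second is the scheme of \cite{EM} in the form we need. It removes a contrast $s^2$ in about $s$ steps, whatever the size of the skew part.

\begin{lemma}\label{lem:em}
Let $A_1,A_2$ be symmetric positive definite, $c$ skew, $s\ge2$ and $\rho:=(s-1)/(s+1)$. Put
\[
 K:=A_1+s^{-2}A_2+c,\qquad K':=s^{-1}(A_1+A_2)+c .
\]
Given $(y,z)$, solve $K'u=f+2s^{-1}(A_1y+A_2z)$ and set $y^+:=-\rho(u-y)$, $z^+:=\rho(u-z)$. This map contracts by $\rho$ in the norm $(A_1(y)+A_2(z))^{1/2}$, and its fixed point satisfies $K^{-1}f=2sz/(s-1)$.
\end{lemma}
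\begin{proof}
For $f=0$, testing with $u$ gives $A_1(u)+A_2(u)=2A_1(y,u)+2A_2(z,u)$. This is the identity $A_1(u-y)+A_2(u-z)=A_1(y)+A_2(z)$, which proves the contraction. At the fixed point $y=-(s-1)u/2$ and $z=(s-1)u/(2s)$. Inserting these into the equation for $u$ gives $Ku=f$.
\end{proof}

\subsection{Pressure preconditioner}
We do not try to approximate the Schur complement. An upper bound for its inverse suffices, provided that it is small on average. Let $\varphi_F(v):=\int_Fv_n$.

\begin{lemma}\label{lem:W}
Fix $\delta>0$. In $O(N^{1+\delta})$ operations one can compute a positive definite form
\begin{equation}\label{eq:W}
 W(g)=\|g-\Pi^0g\|^2+\sum_Z\alpha_Z\Big(\int_Zg\Big)^2,\qquad g\in Q_h,
\end{equation}
and weights $\xi_F\ge0$ with $\sum_F\xi_F\lesssim N^{1+\delta}$, such that the following holds. The numbers $\alpha_Z>0$ are tame, the sets $Z$ are facet-connected unions of elements, and each element lies in $O(1)$ of them. Moreover,
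\begin{enumerate}
\item[(i)] every $g\in Q_h$ equals $\dv v$ for some $v\in\VV$ with $\|v\|_{0,h}^2\lesssim W(g)$;
\item[(ii)] $W(\dv v)\lesssim\|v\|_{0,h}^2+\sum_F\xi_F\varphi_F(v)^2$ for all $v\in\VV$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $\ell$ refers to the \emph{pressure network}. It has the same graph as before and one unit edge to $o$ for each open facet. If there is no open facet, we add a single artificial unit edge to $o$. That edge carries no flux when the sources sum to zero. Apply Lemma~\ref{lem:hier} with $m_x=\deg x+\sigma_x$, so that $M\sim N$. Let $Z$ run over the aggregates of $\PP_0,\dots,\PP_{J-1}$, and on level $j$ put
\[
 \alpha_Z:=\alpha r^j/\beta^j(Z),\qquad\alpha:=J\Lambda^Jr^2 .
\]

For $p:X\to\rr$ let $p_0:=p$ and $p_{j+1}:=\Pi_jp_j$, so that $p_J=0$. By \eqref{eq:approx}, $\ell(p_j)\le(\Lambda r)^j\ell(p)$, and hence
\[
 \sum_{j<J}r^{-j}\|p_j-p_{j+1}\|_{\beta^j}^2\le\alpha\,\ell(p).
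\]
Let $\bar g_T:=\int_Tg$. Since $p_j-p_{j+1}\in V_j$, the Cauchy--Schwarz inequality gives
\[
 \bar g\cdot p=\sum_{j<J}\bar g\cdot(p_j-p_{j+1})\le W(g)^{1/2}\ell(p)^{1/2}.
\]
Choose $p$ with $\ell(p,\cdot)=\bar g$. Its differences along the unit edges form a flow with sources $\bar g$ and squared norm $\ell(p)=\bar g\cdot p\le W(g)$. The lowest order Raviart--Thomas field with these facet fluxes lies in $V_h$ and has divergence $\Pi^0g$. The remainder $g-\Pi^0g$ is the divergence of element bubbles of comparable norm \cite{BBF}. With $\hat v=0$ this proves (i).

The integral of $\dv v$ over $Z$ is a signed sum of at most $\beta^j(Z)$ fluxes through cut edges. By the Cauchy--Schwarz inequality, (ii) holds with $\xi_F:=2\alpha\sum r^j$, where the sum is over the levels $j<J$ on which $F$ is a cut edge. Finally,
\[
 \sum_F\xi_F\le2\alpha\sum_{j<J}r^j\langle\beta^j\rangle\lesssim N^{1+2/J+J\eta}.
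\]
Choose $J$ large and then $\eta$ small.
\end{proof}

Together with Lemma~\ref{lem:stab}, part (i) shows that \eqref{eq:system} is uniquely solvable and has a tame inverse. We now use $W$ in an augmented Lagrangian iteration \cite{FG}. Let
\[
 K_W(u,v):=K_h(u,v)+W(\dv u,\dv v).
\]

\begin{lemma}\label{lem:uzawa}
If $K_W$ has a solver of cost $T\ge N$, then \eqref{eq:system} has a solver of cost $T\log N$.
\end{lemma}
\begin{proof}
Define $\mathcal W:Q_h\to Q_h$ by $(\mathcal Wg,q)=W(g,q)$. It can be applied in $O(N)$ operations. Given $p^i$, solve
\[
 K_W(u^i,v)=f(v)+(p^i,\dv v)+W(g,\dv v)\quad\forall v\in\VV,
\]
and set $p^{i+1}:=p^i-\mathcal W(\dv u^i-g)$. The errors $e=u^i-u$ and $\pi^i=p^i-p$ satisfy
\[
 K_h(e,v)=(\pi^{i+1},\dv v),\qquad\pi^i=\pi^{i+1}+\mathcal W\dv e .
\]
Let $\|\pi\|_*^2:=(\mathcal W^{-1}\pi,\pi)$, so that $\|\pi\|_*=\sup_q(\pi,q)/W(q)^{1/2}$. The first identity, Lemma~\ref{lem:W}(i) and \eqref{eq:stab2} give $\|\pi^{i+1}\|_*\lesssim\|e\|_E$. The second identity gives
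\[
 \|\pi^i\|_*^2\ge\|\pi^{i+1}\|_*^2+2(\pi^{i+1},\dv e)=\|\pi^{i+1}\|_*^2+2\|e\|_E^2 .
\]
Thus the pressure error contracts by a fixed factor, and it controls the velocity error.
\end{proof}

\section{Preconditioners for the velocity}\label{sec:velocity}

\subsection{A multilevel solver on networks}

\begin{theorem}\label{thm:net}
Fix $\delta>0$ and $\lambda\in\mathbb N$. Let a network with a wind and a mass $m$ be given, and let $M:=\langle m\rangle$. Let $a(u)=\sum_ig_i(u)^2$ be a form on $(\rr^{d'})^X$ with
\[
 \ell(u)\le a(u)\le\|u\|_m^2 .
\]
Assume that each linear functional $g_i$ depends only on the values in a connected set $S_i\subset X$, and that each vertex lies in at most $\lambda$ of these sets. Let $G$ be a form that can be applied in $O(M)$ operations, is bounded by $O(1)$ in $a$, and satisfies $G(u,u)\gtrsim a(u)$. Then, after $O(M^{1+\delta})$ operations of setup, $G+c$ has a solver of cost $M^{1+\delta}$.
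\end{theorem}

\begin{proof}
Take the hierarchy of Lemma~\ref{lem:hier}. On $V_j$ define
\[
 a_j:=r^{-j}a+\ell,\qquad K_j(t):=t\,a_j+c,\qquad t\ge1\text{ tame}.
\]
Relative to $a$, the artificial viscosity $\ell$ gains a factor $r$ on each level. We construct solvers of cost $T_j$ for all $K_j(t)$ by downward induction. Since $V_J=\{0\}$, we start with $T_J=0$.

\emph{Sparsity.} We use the indicator functions of the aggregates as a basis of $V_j$. The forms $\ell$ and $c$ then have $O(\langle\beta^j\rangle)$ entries. All terms $g_i^2$ for which $S_i$ lies in a single aggregate are merged into one $d'\times d'$ block for that aggregate. Suppose instead that $S_i$ meets several classes. Since $S_i$ is connected, each of these classes contains a vertex of $S_i$ that is an endpoint of a cut edge in $E$. There are at most $\langle\beta^j\rangle$ such vertices in $X$, so these $g_i$ have at most $d'\lambda\langle\beta^j\rangle$ coefficients in total. Hence, after $O(N)$ operations of setup, $a_j$, $c$ and $\Pi_j$ can be applied on $V_j$ in $O(r^{-j}M)$ operations.

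\emph{A split form.} Let $j<J$ and $\omega:=\omega^j$. For $u\in V_j$ write $U:=\Pi_ju$ and $u':=u-U$, and similarly $v=V+v'$. Define
\[
 D(u):=r^{-1}\|u'\|_\omega^2+a_{j+1}(U).
\]
We claim that
\begin{equation}\label{eq:split}
 \tfrac14a_j(u)\le rD(u)\le5\Lambda r^2a_j(u).
\end{equation}
By \eqref{eq:cut}, $a_j(u')\le2\|u'\|_{\mu^j}^2\le2\|u'\|_\omega^2$. Since also $a_j(U)\le r\,a_{j+1}(U)$, the lower bound follows. For the upper bound, $r^{-j}a(U)\le2a_j(u)+2\|u'\|_\omega^2$, so
\[
 rD(u)=\|u'\|_\omega^2+r^{-j}a(U)+r\ell(U)\le3\big(\|u'\|_\omega^2+r\ell(U)\big)+2a_j(u),
\]
and \eqref{eq:approx} applies.

We also split the convection, by $\hat c(u,v):=c(U,V)+c(u',v')$. We have $D(u)\ge\ell(U)+\|u'\|_{\beta^{j+1}}^2$, because $\omega\ge r\beta^{j+1}$. Therefore \eqref{eq:cut} gives
\begin{equation}\label{eq:cross}
 |(c-\hat c)(u,v)|\le\ell(U)^{1/2}\|v'\|_{\beta^{j+1}}+\ell(V)^{1/2}\|u'\|_{\beta^{j+1}}\le D(u)^{1/2}D(v)^{1/2}.
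\end{equation}

\emph{Removing the contrast.} Put
\[
 s:=r\sqrt{10\Lambda},\qquad A_2:=trD,\qquad A_1:=t\,a_j-s^{-2}A_2 .
\]
By \eqref{eq:split}, $\frac12t\,a_j\le A_1\le4A_2$, and $K_j(t)=A_1+s^{-2}A_2+c$. By Lemma~\ref{lem:em}, a solve with $K_j(t)$ reduces to $O(r\Lambda^{1/2}\log M)$ solves with $K':=s^{-1}(A_1+A_2)+c$.

\emph{Decoupling.} Let $\gamma:=r/s=(10\Lambda)^{-1/2}$. Then
\[
 \gamma\,tD\le s^{-1}(A_1+A_2)\le5\gamma\,tD\le2tD .
\]
By \eqref{eq:cross} and $t\ge1$, the form $K'-\hat c$ is bounded by $3$ in $tD$, and it is coercive with constant $\gamma$. By Lemma~\ref{lem:damped}, a solve with $K'$ reduces to $O(\Lambda\log M)$ solves with
\[
 \hat K:=\tau tD+\hat c,\qquad\tau:=9/\gamma .
\]

\emph{The two blocks.} The form $\hat K$ is block diagonal with respect to $V_j=V_{j+1}\oplus\ker\Pi_j$. On $V_{j+1}$ it equals $K_{j+1}(\tau t)$, which has a solver by induction. On $\ker\Pi_j$ it equals $\tau tr^{-1}(\cdot,\cdot)_\omega+c$. Here $\tau t\ge1$, and $c$ is bounded by $2$ in $\|\cdot\|_\omega^2$ by \eqref{eq:cut}. We apply Lemma~\ref{lem:damped} to this block, with the inner product $(\cdot,\cdot)_\omega$ and no skew part in the preconditioner. It takes $O(r^2\log M)$ steps. Each costs $O(r^{-j}M)$, since the Riesz map on $\ker\Pi_j$ is a diagonal scaling followed by $I-\Pi_j$.

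\emph{Cost.} Altogether,
\[
 T_j\lesssim r\Lambda^{3/2}(\log M)^2\big(T_{j+1}+r^{2-j}M\log M\big).
\]
The factor $r$ in front is offset by the factor $r^{-j}$ in the size of the levels. Therefore
\[
 T_0\lesssim r^3M\big(\Lambda^{3/2}(\log M)^3\big)^J\lesssim M^{1+3/J+2J\eta}.
\]
Finally, $a\le a_0\le2a$. Lemma~\ref{lem:damped} with $D=a_0$ reduces a solve with $G+c$ to $O(\log M)$ solves with $K_0(t)$, for a constant $t\ge1$. Choose $J$ large and then $\eta$ small.
\end{proof}

\subsection{The auxiliary space}\label{ssec:aux}

It remains to bring $K_W$ into the form of Theorem~\ref{thm:net}. The piecewise constant fields serve as the auxiliary space.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The case \eqref{eq:core}.} We use the velocity network. Consider pairs $y=(\bar u,u')$ and $z=(\bar v,v')$ in $(\rr^d)^X\times\VV$, and write $u:=\mathcal I\bar u+u'$ and $v:=\mathcal I\bar v+v'$. Define
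\[
 \mathcal K(y,z):=K_W(u,v)+(\bar u-Pu)\cdot(\bar v-Pv).
\]
Suppose that $\mathcal K(y,z)=f(v)$ for all $z$. Testing with those $z$ for which $v=0$ gives $\bar u=Pu$, and then $K_Wu=f$. So it suffices to solve with $\mathcal K$.

We regard $y$ as a function on $X$ by storing at $T$ the vector $\bar u_T$ and the degrees of freedom of $u'$ assigned to $T$. To make the block size $d'$ constant, we pad with decoupled unknowns on which $\mathcal K$ is the identity. These satisfy all estimates below trivially. The symmetric part of $\mathcal K$ is
\[
 \mathfrak a(y)=\|u\|_E^2+W(\dv u)+|\bar u-Pu|^2 .
\]
We check the hypotheses of Theorem~\ref{thm:net}, with $a$ a constant multiple of $\mathfrak a$.

Since $u'=(u-\mathcal IPu)+\mathcal I(Pu-\bar u)$, estimate \eqref{eq:stab1} gives $|u'|^2+\ell(\bar u)\lesssim\mathfrak a(y)$. As $\ell(u')\lesssim|u'|^2$, we obtain $\ell(y)\lesssim\mathfrak a(y)$.

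By \eqref{eq:stab1} and Lemma~\ref{lem:W}(ii), $\mathfrak a(y)\lesssim\sum_T(1+\xi_T)|y_T|^2$, where $\xi_T$ is the sum of $\xi_F$ over the facets assigned to $T$. This provides a mass with $N\le M\lesssim N^{1+\delta}$.

Apart from the sum over $Z$ in \eqref{eq:W}, $\mathfrak a$ consists of $O(1)$ positive semidefinite terms per element. Each depends on $y$ only within graph distance two of that element, and is a sum of $O(1)$ squares. The functional $\int_Z\dv u$ depends only on $y$ in $Z$ and its neighbours, which form a connected set. Thus the sets $S_i$ are connected and have bounded overlap.

Let $G:=\mathcal K-c$. It can be applied in $O(N)$ operations, and $G(y,y)=\mathfrak a(y)$. Its skew part is
\[
 \big(c_h(u,v)-c(Pu,Pv)\big)+\big(c(Pu,Pv)-c(\bar u,\bar v)\big)-c(u',v').
\]
The first term is bounded by $O(1)$ in $\mathfrak a$ by \eqref{eq:stab2}. The second equals $c(Pu,Pv-\bar v)-c(\bar v,Pu-\bar u)$. It and the third are bounded by \eqref{eq:cut} for the partition into singletons.

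Theorem~\ref{thm:net} and Lemma~\ref{lem:uzawa} now give a solver of cost $N^{1+\delta}$ for \eqref{eq:system}, after renaming $\delta$.

\emph{The general case.} Assume \eqref{eq:ass} with $h=\nu_*=1$. The form $a_h+(\cdot,\cdot)_{1,h}$ satisfies \eqref{eq:core}. Let $\mathcal A'$ be its saddle point matrix and $\|\cdot\|_{E'}$ its energy norm, and let $\mathcal A$ be the matrix of \eqref{eq:system}. We iterate
\[
 x\mapsto x+(\mathcal A')^{-1}\big((f,g)-\mathcal Ax\big).
\]
If $(e,\pi)$ is the error, then the next error satisfies $\dv e^+=0$ and
\[
 K_h(e^+,v)+(e^+,v)_{1,h}-(\pi^+,\dv v)=(e,v)_{1,h}.
\]
By \eqref{eq:ass}, $\|\cdot\|_{1,h}^2\le\frac{\kappa}{1+\kappa}\|\cdot\|_{E'}^2$. Testing with $e^+$ therefore gives $\|e^+\|_{E'}\le(1-\frac1{2\kappa})\|e\|_{E'}$. Moreover, $\|\pi^+\|$ is at most a tame multiple of $\|e\|_{E'}$. For a large fixed $C$, the iteration thus contracts by $1-\frac1{4\kappa}$ in the norm $\|e\|_{E'}+(\kappa N)^{-C}\|\pi\|$. In particular $\mathcal A$ is invertible.

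The rate $1-\frac1{8\kappa}$ is retained if $(\mathcal A')^{-1}$ is applied with accuracy $(\kappa N)^{-C'}$ for a large fixed $C'$. This accuracy takes $O(\log(\kappa N))$ defect corrections with the solver from the first part. After $O(\kappa\log(\kappa N/\tol))$ outer steps the relative error is below $\tol$ divided by any fixed power of $N$.

Finally we remove the residual $g-\dv\tilde u$. We route its element integrals along a spanning tree of the pressure network and add bubbles, as in the proof of Lemma~\ref{lem:W}. This takes $O(N)$ operations and multiplies the error by a tame factor. Renaming $\delta$ once more gives the stated cost.
\end{proof}

\section{Conclusions}

On quasi-uniform meshes, neither the shape of the domain nor a large global Reynolds number prevents the solution of the discrete Stokes and Oseen equations in almost linear time. For the full gradient this holds for every combination of the four boundary conditions. For the symmetric gradient with traction boundaries, or with gently curved slip or outflow boundaries, the discrete Korn constant remains in the bound, and we do not know whether it can be removed. We have not treated graded meshes or the dependence on $k$. The result is a bound on the operation count. Its constants grow rapidly as $\delta\to0$, and we make no claim about practical performance.

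\appendix

\section{The Korn inequality}\label{app:korn}

We combine a nodal interpolation like that of \cite[Lemma~1]{KLS} with the identity for polyhedra in \cite{BP}.

\begin{proof}[Proof of Lemma~\ref{lem:korn}]
Let $h=1$ and let $e_T^2$ be the contribution of $T$ to $\|u\|_{\eps,h}^2$. By Korn's inequality on $T$ there is a rigid motion $\rho_T$ with $\|u-\rho_T\|_{H^1(T)}\lesssim e_T$. Since $k\ge2$, the projection $\Pi^{k-1}$ preserves $\rho_T$, and so
\[
 \|u_nn+\hat u-\rho_T\|_{\partial T}\lesssim e_T .
\]
The function $u_nn+\hat u$ is single valued, and $R_F$ annihilates it on each boundary facet $F$.

For a vertex $z$ let $e_z^2:=\sum_{T\ni z}e_T^2$. The elements at $z$ are connected through facets containing $z$, because $\Omega$ is Lipschitz. Hence
\[
 |\rho_T(z)-\rho_{T'}(z)|+|R_F\rho_T(z)|\lesssim e_z
\]
for all elements $T,T'$ and boundary facets $F$ that contain $z$. Pick one $T\ni z$, and let $v(z)$ be the orthogonal projection of $\rho_T(z)$ onto the kernel of $\sum_{F\ni z}R_F$. Then $|v(z)-\rho_{T'}(z)|\lesssim\theta^{-1}e_z$ for all $T'\ni z$. The continuous piecewise linear field $v$ with these nodal values satisfies $R_Fv=0$ on each boundary facet, and
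\[
 \sum_T\|\nabla(u-v)\|_T^2\lesssim\theta^{-2}\|u\|_{\eps,h}^2 .
\]
Integration by parts on each element gives
\[
 2\|\eps(v)\|^2-\|\nabla v\|^2-\|\dv v\|^2=\sum_T\sum_{F\subset\partial T}\int_Fv_t\cdot\nabla_Fv_n-v_n\dv_Fv_t .
\]
The contributions of interior facets cancel. Those of boundary facets vanish, since $v_n=0$ or $v_t=0$ there. Thus $\|\nabla v\|^2\le2\|\eps(v)\|^2$, and the triangle inequality completes the proof.
\end{proof}

\section{The aggregation hierarchy}\label{app:hier}

We use two deterministic graph algorithms. They apply to graphs with $O(M)$ vertices and edges and with positive, tame integer weights, and for fixed $\eta>0$ both take $O(M^{1+\eta})$ operations. We write $w(S,S')$ for the weight of the edges between disjoint sets $S$ and $S'$.
\begin{enumerate}
\item[(ED)] \cite[Corollary~2.5]{LS}. Given vertex weights $\rho$ and $\epsilon\in(0,1]$, one can compute a partition into clusters $Z$ such that $\sum_Zw(Z,Z^c)\le\epsilon\langle\rho\rangle$ and
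\[
 w(S,Z\setminus S)\ge\psi\min\{\rho(S),\rho(Z\setminus S)\}\qquad\forall S\subset Z,
\]
where $\epsilon M^{-\eta}\lesssim\psi\le\epsilon$.
\item[(MF)] \cite[Theorem~1.1]{BCKLPPSS}. One can compute an exact maximum flow, and hence a minimum cut, between two given vertices.
\end{enumerate}

\begin{lemma}\label{lem:step}
Let $H$ be such a graph, with vertex weights $\mu$ that dominate the weighted degrees and a vertex $o$ with $\mu_o=\langle\mu\rangle/2$. Let $r\ge1$ be a tame integer. In $O(M^{1+\eta}\log M)$ operations one can compute a partition of $H$ whose cut edges weigh at most $\langle\mu\rangle/(7r)$ and whose cut degree $\beta$ has the following property. For every scalar $u$ with $u_o=0$ there is a $v$, constant on the classes and with $v_o=0$, such that
\[
 \|u-v\|_{\mu+r\beta}^2\lesssim r^2M^{2\eta}(\log M)\,\ell_H(u),\qquad\ell_H(u):=\sum_{xy}w_{xy}(u_x-u_y)^2 .
\]
\end{lemma}

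\begin{proof}
\emph{Construction.} We work in rounds. Let $Y_0$ be the set of all vertices. In round $i$ put
\[
 \rho^i_x:=\mu_x+r\,w(x,Y_i^c)\qquad\text{for }x\in Y_i,
\]
and apply (ED) to the subgraph on $Y_i$, with weights $\rho=\rho^i$ and $\epsilon=1/(8r)$. For $x$ in a cluster $Z$ let $\zeta_x:=w(x,Y_i\setminus Z)$. For each $Z$ let $S_Z\subset Z$ minimize
\[
 \Phi_Z(S):=w(S,Z\setminus S)+\zeta(Z\setminus S)+r^{-1}\rho(S).
\]
This is a minimum cut problem, in which $x$ is joined to a source with capacity $\zeta_x$ and to a sink with capacity $\rho_x/r$. One call of (MF) treats all clusters. The nonempty sets $Z':=Z\setminus S_Z$ become classes of the partition, and $Y_{i+1}:=\bigcup_ZS_Z$.

\emph{Cut weight.} Comparison with $S=\emptyset$ gives
\[
 \sum_Z\Phi_Z(S_Z)\le\zeta(Y_i)\le\frac{\rho^i(Y_i)}{8r}.
\]
The left side dominates $r^{-1}\rho^i(Y_{i+1})$ plus the weight of all edges newly cut in round $i$. These include the edges between $Y_{i+1}$ and $Y_i\setminus Y_{i+1}$. Therefore $\rho^{i+1}(Y_{i+1})\le\rho^i(Y_i)/8$. It follows that there are $O(\log M)$ rounds and that the total cut weight is at most $\langle\mu\rangle/(7r)$. It also follows that $o\notin Y_1$.

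\emph{Approximation.} Fix a round and a cluster $Z$. Let $\ell_Z$ be the part of $\ell_H$ that comes from edges inside $Z$, and let $u_Z$ be a $\rho$-median of $u$ on $Z$. For the cluster containing $o$ we may take $u_Z=0$, since $o$ carries at least half of its weight. Norms below are taken over $Z$.

The support of $\phi:=(u-u_Z)_\pm$ carries at most half of $\rho(Z)$. We integrate the inequality in (ED) over the level sets of $\phi^2$ and use that $\rho$ dominates the degrees:
\[
 \psi\|\phi\|_\rho^2\le\sum_{xy\subset Z}w_{xy}|\phi_x^2-\phi_y^2|\le\sqrt2\,\ell_Z(\phi)^{1/2}\|\phi\|_\rho .
\]
Adding the squared bounds for both signs gives Cheeger's inequality
\begin{equation}\label{eq:cheeger}
 \|u-u_Z\|_\rho^2\le2\psi^{-2}\ell_Z(u).
\end{equation}

For $x\in Z'$ let $\zeta'_x:=\zeta_x+w(x,S_Z)$, so that $\mu_x+r\beta_x=\rho_x+r\zeta'_x$. For $S\subset Z'$, the inequality $\Phi_Z(S_Z\cup S)\ge\Phi_Z(S_Z)$ reads
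\[
 \zeta'(S)\le w(S,Z'\setminus S)+r^{-1}\rho(S).
\]
We integrate it over the level sets of $(u-u_Z)^2$ and obtain, as above,
\[
 \sum_{x\in Z'}\zeta'_x(u_x-u_Z)^2\le\sqrt2\,\ell_Z(u)^{1/2}\|u-u_Z\|_\rho+r^{-1}\|u-u_Z\|_\rho^2 .
\]
With \eqref{eq:cheeger} and $r\le\psi^{-1}$ this yields
\[
 \sum_{x\in Z'}(\mu_x+r\beta_x)(u_x-u_Z)^2\le6\psi^{-2}\ell_Z(u).
\]
Set $v:=u_Z$ on $Z'$ and sum over clusters and rounds. Each edge appears at most once per round, and $\psi^{-1}\lesssim rM^\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hier}]
Suppose that $\PP_j$ has been constructed. If it has no aggregates, put $\PP_{j+1}:=\PP_j$. Otherwise contract each class to a vertex and add the weights of parallel edges. Give each aggregate $Z$ the weight $\mu^j(Z)$, and give the class of $o$ the sum of these weights. The vertex weights then dominate the degrees, and multiplying all weights by $N^2r^j$ makes them tame integers.

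Apply Lemma~\ref{lem:step} with $\eta/3$ in place of $\eta$, and split the resulting aggregates into their connected components. The splitting cuts no further edges and only enlarges the space. This defines $\PP_{j+1}$, and by induction its aggregates are connected in $(X,E)$.

The contracted graph has total vertex weight at most $2\langle\mu^j\rangle$, so $\langle\beta^{j+1}\rangle\le\langle\mu^j\rangle/r$. Starting from $\langle\mu^0\rangle\le2M$, we obtain $\langle\mu^j\rangle\le(j+2)r^{-j}M$. In particular $\langle\beta^J\rangle<1$, so $\PP_J$ has no aggregates. This proves (i).

For $u\in V_j$ let $u':=u-\Pi_ju$. Lemma~\ref{lem:step}, applied to each component, gives $\|u'\|_{\omega^j}^2\lesssim M^\eta r^2\ell(u)$. Only edges cut by $\PP_{j+1}$ contribute to $\ell(\Pi_ju)$, so
\[
 r\,\ell(\Pi_ju)\le2r\,\ell(u)+4r\|u'\|_{\beta^{j+1}}^2\le2r\,\ell(u)+4\|u'\|_{\omega^j}^2 .
\]
Together these two bounds prove \eqref{eq:approx}.
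\end{proof}

\end{document}
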